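\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{{\rm d}}
\newcommand{\Id}{{\rm Id}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\title{Rotational symmetry of almost conical thin sheets\\ for every deficit angle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
A thin elastic sheet with a missing sector, glued along the cut, is expected to relax to a surface of revolution. M\"uller and Olbermann constructed energy minimizers for an infinite sheet after imposing this symmetry and passing to the von K\'arm\'an limit. We remove both assumptions. For every deficit angle in $(0,2\pi)$, the renormalized geometrically nonlinear energy has exactly one minimizer up to Euclidean isometries, and it is an embedded surface of revolution. We find the leading correction to the cone at infinity. Uniqueness and symmetry also hold for all sufficiently thin sheets of finite radius with free boundary.
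\end{abstract}

\section{Introduction}

Conical points are among the basic structures at which a thin sheet concentrates its elastic energy \cite{Witten}. The simplest is the \emph{regular cone}, or positive disclination: a sector of angle $\beta$ is taken out of a disc and the two edges are joined. The circular cone is then free of stretching, but its bending energy is infinite, so the tip has to be rounded. This has been studied numerically, for instance in \cite{SN,LW}.

M\"uller and Olbermann \cite{MO} treated radially symmetric deformations of an infinite sheet in the von K\'arm\'an limit $\beta\to0$. They proved that the renormalized energy has minimizers, and that these approach an explicit profile at a stretched exponential rate. They left open whether unconstrained minimizers are symmetric.

Olbermann later obtained lower bounds without symmetry \cite{O16,O17,O18}. For a closely related nonlinear model, \cite{O18} determines the minimal energy up to $O(h^2)$, where $h$ is the thickness, and shows that almost minimizers converge to the circular cone away from the tip as $h\to0$. Kupferman, Maor and Padilla-Garza \cite{KMP} have proved scaling laws in three-dimensional elasticity. Estimates of this precision do not determine the shape of the tip, whose energy is itself of order $h^2$. Moreover, symmetry can fail when the cone is indented \cite{COT}.

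We work with the nonlinear energy from which \cite[Section 2]{MO} starts. For $\beta\in(0,2\pi)$ put
\[
m=\frac{2\pi}{2\pi-\beta}=\sqrt{1+\e^2}\in(1,\infty).
\]
Let $\mathcal C_R$ be the cone $0<r<R$, $\varphi\in\R/\frac{2\pi}m\mathbb Z$, with the flat metric $\d r^2+r^2\d\varphi^2$. Define
\[
I_h^R(y)=\int_{\mathcal C_R}|\nabla y^T\nabla y-\Id|^2+h^2|\nabla^2y|^2 .
\]
No boundary conditions are imposed. For the infinite sheet we use the space $\W=\{y\in W^{2,2}_{\rm loc}(\mathcal C_\infty;\R^3):I^1_h(y)<\infty\}$ and the renormalized energy
\[
\hat I_h(y)=\lim_{R\to\infty}\Big(I_h^R(y)-\frac{2\pi\e^2}{m}h^2\log\frac Rh\Big).
\]

\begin{theorem}\label{main}
Let $\beta\in(0,2\pi)$ and $h>0$.
\begin{itemize}
\item[(i)] The functional $\hat I_h:\W\to\R\cup\{+\infty\}$ is well defined and attains a finite minimum. The minimizer is unique up to isometries of $\R^3$. It has the form
\begin{equation}\label{radial}
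y=\big(U(r)\cos m\varphi,\ U(r)\sin m\varphi,\ V(r)\big),\qquad U>0,\quad V'>0,
\end{equation}
with $U,V$ smooth for $r>0$.
\item[(ii)] As $r\to\infty$,
\begin{align*}
U(r)&=\frac rm\Big(1+\frac{1-\e^2}{4}\frac{h^2}{r^2}+O\big((h/r)^{5/2}\big)\Big),\\
V'(r)&=\frac\e m\Big(1-\frac{h^2}{2r^2}+O\big((h/r)^{9/4}\big)\Big).
\end{align*}
\item[(iii)] There is $R_0(\beta)$ such that, for $R/h\ge R_0(\beta)$, the functional $I_h^R$ has a unique minimizer up to isometries of $\R^3$. It is again of the form \eqref{radial}.
\end{itemize}
\end{theorem}

By \eqref{radial} the minimizer is injective, so the self-penetration observed in \cite[Remark 1]{MO} does not occur. By (ii), the slope $V'$ converges only algebraically. The stretched exponential rate of \cite{MO} is thus particular to the von K\'arm\'an limit. We make no claim for $R/h<R_0(\beta)$, or for the different bending term of \cite{O18}.

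The proof starts from a known principle. The stretching energy is convex in the metric, so a critical point is a global minimizer if the quadratic form obtained by freezing its stress is nonnegative. This is the gap function criterion of Gao and Strang \cite{GS}. Combined with ground state substitutions, it has been used for Ginzburg--Landau problems in \cite{INSZ}, and for gradient fields in \cite{INN}.

The difficulty is to verify the criterion when the stress is neither explicit nor small. Our main tools are two identities that come from dilations, see Proposition \ref{budget}. They fix a weighted $L^2$ norm of the stress exactly, and they bound its derivative. With them we show that the normal component of $\Delta y$ cannot acquire a zero as $\beta$ varies. This settles the two lowest Fourier modes. The same identities control a Riccati equation that governs all the other modes.

Section \ref{model} rewrites the energy. Radial minimizers are constructed in Section \ref{existence}, and Section \ref{decay} describes them at infinity. Sections \ref{sign} and \ref{higher} treat the low and the high modes. Section \ref{final} completes the proof.

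\medskip\noindent
{\bf Notation.} A dot denotes $\partial_t$, and integrals are taken with respect to $\d t$ unless another measure is shown. Norms $\|\cdot\|$ are $L^2$ norms. Unless stated otherwise, the constants $C,c>0$ are locally uniform in $m\in(1,\infty)$. We abbreviate
\[
E=\e^2=m^2-1,\qquad n=m^2-2 .
\]

\section{The model}\label{model}

{\bf Logarithmic variables.} Let $\rho=e^{2t}=2r^2/h^2$, and let $t=T$ correspond to $r=R$. Write $y_1=\partial_ry$, $y_2=r^{-1}\partial_\varphi y$, and let $\Sigma=(y_i\cdot y_j-\delta_{ij})$ be the strain. Then $I_h^R=\frac{2\pi h^2}m\I^T$, where
\[
\I^T(y)=\int_{-\infty}^T\Big\langle|\dot y_1|^2+2|\dot y_2|^2+|\partial_\varphi y_2+y_1|^2+\frac\rho2|\Sigma|^2\Big\rangle
\]
and $\langle\cdot\rangle$ is the average over $\varphi$. We put $\I^\infty=\lim_{T\to\infty}(\I^T-ET)$. Minimizing $\hat I_h$ is equivalent to minimizing $\I^\infty$.

\medskip\noindent
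{\bf Fourier modes.} Expand the components of $y$ in a real trigonometric basis that is orthonormal for $\langle\cdot\rangle$. The frequencies are $k=0,m,2m,\dots$. To a coefficient $F(r)$ of frequency $k$ we associate $f=F'$ and $\phi=kF/r$, so that $\dot\phi+\phi=kf$. Summing over all coefficients, set
\[
u=\langle|y_1|^2\rangle=\sum f^2,\quad v=\langle|y_2|^2\rangle=\sum\phi^2,\quad \sigma=(a,b)=(u-1,v-1).
\]
The bending density is $\sum(\dot f^2+2\dot\phi^2+(f-k\phi)^2)$. Since $m>1$, it is at least $c(u+v)$. Hence $\I^0<\infty$ implies that $u,v$ are bounded for $t\le0$ and vanish at $-\infty$. An integration by parts gives
\begin{equation}\label{energy}
\I^T=\int_{-\infty}^T\Big[\sum\big(\dot f^2+2\dot\phi^2+(k^2-m^2)\phi^2\big)+u+nv+\frac\rho2\langle|\Sigma|^2\rangle\Big]-v(T).
\end{equation}

\noindent
{\bf Renormalization.} Write the integrand in \eqref{energy} as $E-\frac{1+n^2}{2\rho}+\mathfrak e$. Jensen's inequality gives
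\begin{equation}\label{dens}
\mathfrak e\ge\sum(\dot f^2+2\dot\phi^2)+\frac\rho2|\sigma-\bar\sigma|^2,\qquad \bar\sigma=(\bar a,\bar b)=-\frac{(1,n)}\rho .
\end{equation}

\begin{lemma}\label{coercive}
For large $T$ we have $\I^T-ET\ge\I^0+\frac12\int_0^T\mathfrak e-C$. The limit $\I^\infty$ exists in $\R\cup\{+\infty\}$. If it is finite, then $u,v\to1$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Apply $\sup f^2\le C\|f\|(\|f\|+\|\dot f\|)$ on $(T-1,T)$ to $\sqrt u-1$ and $\sqrt v-1$. By \eqref{dens},
\begin{equation}\label{trace}
|\sigma(T)|\le C\rho(T)^{-1/4}\Big(1+\int_{T-1}^T\mathfrak e\Big).
\end{equation}
All claims now follow from \eqref{energy}.
\end{proof}

\noindent
{\bf Radial deformations.} A map as in \eqref{radial}, without the sign conditions, is described by its \emph{profile} $(w,q)$. For such maps \eqref{dens} is an equality. The following notation is used throughout:
\[
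\boxed{\begin{gathered}
w=V',\qquad q=mU/r,\qquad p=U'=(\dot q+q)/m,\qquad P=(p,w),\\
u=|P|^2,\qquad v=q^2,\qquad g=(g_1,g_2)=\sqrt\rho\,\sigma,\\
(A,B)=\rho\,\sigma,\qquad A_1=A+1,\qquad B_1=B+n .
\end{gathered}}
\]
Quantities with a tilde belong to a second profile. With the stress $(A,B)$ frozen, let
\[
L[\tilde w,\tilde q]=|\dot{\tilde P}|^2+2\dot{\tilde q}^2+A_1\tilde u+B_1\tilde v .
\]
Expanding the stretching term yields
\begin{equation}\label{diff}
\I^T(\tilde w,\tilde q)-\I^T(w,q)=\int_{-\infty}^T\Big(L[\tilde w,\tilde q]-L[w,q]+\frac\rho2|\tilde\sigma-\sigma|^2\Big)-(\tilde v-v)(T).
\end{equation}

\section{Existence of radial minimizers}\label{existence}

From now on $T$ is large or infinite. A cone cut off near its tip has $\I^T-ET\le C$. By Lemma \ref{coercive}, minimizing sequences of profiles are bounded in $W^{1,2}_{\rm loc}\times W^{2,2}_{\rm loc}$. The direct method gives a minimizing profile, and $\I^0+\int_0^T\mathfrak e\le C$.

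By \eqref{trace} and the $L^2$ bound on $\ddot q$, both $\sigma$ and $\dot q$ tend to $0$ as $t\to\infty$, uniformly in $T$. We may replace $w$ by $|w|$ and $q$ by $-q$. Thus we may assume
\begin{equation}\label{normal}
w\ge0,\qquad (p,w,q)\to(1/m,\e/m,1)\quad\text{as }t\to\infty,\text{ uniformly in }T\ge t.
\end{equation}
Until Section \ref{final}, \emph{minimizer} means a minimizing profile normalized in this way.

The Euler--Lagrange equations are those of $L$:
\begin{equation}\label{EL}
\ddot w=A_1w,\qquad \tfrac1m(\partial_t-1)(A_1p-\ddot p)+2\ddot q=B_1q .
\end{equation}
They form a first order system for $(w,\dot w,q,p,\dot p,A_1p-\ddot p)$. In particular minimizers are smooth and $w>0$. At an interior maximum of $w$ we have $A_1\le0$, so $u<1$ there. Hence
\begin{equation}\label{wle1}
w\le1\qquad\text{if }T=\infty .
\end{equation}

\begin{lemma}\label{compact}
Let $m_i\to m>1$ and $T_i\to\infty$, where $T_i=\infty$ is allowed. Minimizers for $(m_i,T_i)$ have a subsequence that converges in $C^\infty_{\rm loc}$ to a minimizer for $(m,\infty)$.
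\end{lemma}
\begin{proof}
The energy bound and \eqref{EL} give compactness. The energy is lower semicontinuous by \eqref{energy}--\eqref{trace}. Conversely, let $(w,q)$ minimize for $(m,\infty)$. Let $\chi$ be a cutoff function that vanishes near $-\infty$ and equals $1$ near $+\infty$. Define $w_i>0$ by $w_i^2=w^2+\chi p^2(1-m^2/m_i^2)$. For the parameter $m_i$, the profile $(w_i,q)$ has the original $u,v$ near $+\infty$. Its renormalized energy therefore converges to that of $(w,q)$.
\end{proof}

\noindent
{\bf Completing squares.} Suppose that functions $\gamma,s,\mu,\theta,A_1,B_1$ satisfy
\begin{equation}\label{ric}
\begin{gathered}
\dot\gamma=A_1-\gamma^2,\qquad \dot\mu=2s(1-\mu)-\theta+\mu(1-\gamma),\\
\dot\theta=B_1-m^2\mu^2-2\mu\gamma-2(1-\mu)s^2 .
\end{gathered}
\end{equation}
Comparing coefficients shows that every profile satisfies
\begin{equation}\label{cal}
\begin{split}
L[\tilde w,\tilde q]={}&\partial_t\big(\gamma\tilde u+\mu\dot{\tilde v}+\theta\tilde v\big)+(\dot{\tilde w}-\gamma\tilde w)^2\\
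&+(\dot{\tilde p}-\gamma\tilde p-m\mu\tilde q)^2+2(1-\mu)(\dot{\tilde q}-s\tilde q)^2 .
\end{split}
\end{equation}
For a minimizer we choose $\gamma=\dot w/w$ and, wherever $q>0$,
\[
s=\frac{\dot q}q,\qquad \mu=\frac{\dot p-\gamma p}{mq},
\]
and we define $\theta$ by the second equation in \eqref{ric}. The three squares then vanish for $(w,q)$. The first equation in \eqref{ric} follows from \eqref{EL}. So does the third: if we used it to define $B_1$, then \eqref{cal} would show that $q$ solves \eqref{EL} with this coefficient, and \eqref{EL} determines $B_1$. The definitions also give
\begin{equation}\label{prim}
\dot u=2\gamma u+2\mu v(1+s),\quad \dot v=2sv,\quad \dot s=m^2\mu+(1+s)(\gamma-s).
\end{equation}
By \eqref{diff} and \eqref{cal}, the natural boundary conditions for $T<\infty$ are
\begin{equation}\label{bc}
\gamma(T)=\mu(T)=0,\qquad\theta(T)=1 .
\end{equation}

\noindent
{\bf Behaviour at the tip.} We use Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL} in the following form. If the matrix $M$ has distinct real eigenvalues, each nonzero solution of $\dot x=(M+O(e^{2t}))x$ equals $e^{\lambda t}(x_0+o(1))$ as $t\to-\infty$, for some eigenpair $(\lambda,x_0)$ of $M$.

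In \eqref{EL} we have $A,B=O(\rho)$. The exponents are $\pm1$ for $w$ and $\pm m\pm1$ for $q$. Hence $w,q,p,\dot p$ decay exponentially and $\gamma(-\infty)=1$. If $q>0$, then $s,\mu,\theta$ and their first derivatives are bounded near $-\infty$.

\medskip\noindent
{\bf Two identities.} Put $X=p\dot\gamma+mq\dot\mu$ and
\begin{align*}
K&=(1-\gamma^2)u+\dot\mu\dot v+v\big(n-m^2\mu^2-2\mu\gamma-2(1-\mu)s^2\big),\\
\J&=\tfrac12(\dot\gamma\dot u+\dot\mu\ddot v+\dot\theta\dot v).
\end{align*}
These arise from the first and second variation under translations in $t$. Differentiation, using \eqref{ric} and \eqref{prim}, gives $\dot K=-A\dot u-B\dot v$, that is,
\begin{equation}\label{K}
\partial_t\big(K+\tfrac12|g|^2\big)=|g|^2 .
\end{equation}
In the same way,
\[
\dot\J=u\dot\gamma^2+2v(1+s)\dot\gamma\dot\mu+m^2v\dot\mu^2+2(1-\mu)v\dot s^2+\tfrac12(\dot A\dot u+\dot B\dot v),
\]
which we rewrite as
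\begin{equation}\label{J}
\dot\J=w^2\dot\gamma^2+X^2+2(1-\mu)v\dot s^2+\tfrac12\big(|\dot g|^2-|g|^2\big).
\end{equation}

\section{Decay properties}\label{decay}

\begin{lemma}\label{hole}
For large $t\le T$, every minimizer satisfies
\[
\mathcal F(t):=\int_t^T\mathfrak e\le C\big(\rho(t)^{-2}+\rho(T)^{-3/4}\big).
\]
\end{lemma}
\begin{proof}
We use hole filling. Near the limit in \eqref{normal}, a profile is determined by $\sigma$, and $|\dot P|^2+2\dot q^2$ is comparable to $|\dot\sigma|^2+\ddot b^2$. Fix $l\in(0,1)$. Let $t\le T-l$ be large depending on $l$, so that in particular $l^{-4}\le\rho(t)$.

Compare with the strain $\bar\sigma+\chi(\sigma-\bar\sigma)$, where $\chi$ decreases from $1$ to $0$ on $[t,t+l]$. Minimality gives
\[
\mathcal F(t)\le C\big(\mathcal F(t)-\mathcal F(t+l)\big)+C\rho(t)^{-2}+|b-\bar b|(T),
\]
with $C$ independent of $l$. Interpolating between $b-\bar b$ and its second derivative, we bound the last term by $C\rho(T)^{-3/8}(\mathcal F(t)+\rho(t)^{-2})^{1/2}$. Thus
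\[
\mathcal F(t+l)\le(1-c)\mathcal F(t)+C\big(\rho(t)^{-2}+\rho(T)^{-3/4}\big).
\]
Choose $l$ with $1-c<e^{-4l}$ and iterate.
\end{proof}

The next estimate will also be needed as $m\to\infty$, so we keep track of $m$.

\begin{lemma}\label{reg}
Suppose that a minimizer satisfies $0<c_0\le w,q\le2$ and $|p|\le2$ on $[t_1,T)$, and that
\[
\delta^2:=\frac m{\rho(t_1)}+\int_{t_1}^T\Big(\frac{|\dot P|^2+\dot q^2}m+\frac{|g|^2}{m^3}\Big)\le1 .
\]
Then on each unit interval in $[t_1+1,T-1]$, with $C$ depending only on $c_0$,
\[
\int\big(\dot\gamma^2+m^2\dot\mu^2+|\dot g|^2\big)\le Cm^3\delta^2,\qquad |\gamma|/m+|\mu|\le C\delta .
\]
\end{lemma}
\begin{proof}
The definitions give $|s|\le Cm$ and
\[
\gamma^2+m^2\mu^2+s^2+\dot u^2+m^{-2}(\dot s^2+\ddot v^2)\le C(|\dot P|^2+\dot q^2).
\]
Let $\chi$ be a cutoff function for the interval, and set
\[
M^2=m^{-3}\int\chi^2(\dot\gamma^2+m^2\dot\mu^2+|\dot g|^2).
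\]
Interpolation gives $\sup\chi^2(\mu^2+\gamma^2/m^2)\le C\delta(\delta+M)$. Moreover,
\[
\dot\theta\dot v=(g_2+n\rho^{-1/2})(\dot g_2-g_2)-2sv\big(m^2\mu^2+2\mu\gamma+2(1-\mu)s^2\big).
\]
It follows that $\int(\chi|\J|+\chi^2|\mu|v\dot s^2)\le Cm^3\delta(\delta+M)$. Testing \eqref{J} with $\chi^2$ now yields $M^2\le C\delta(\delta+M)$.
\end{proof}

\begin{cor}\label{tail}
The $W^{1,2}(t-1,t)$ norms of $\gamma,\mu,s,g$ tend to $0$ as $t\to\infty$, uniformly in $T\ge t$ and locally uniformly in $m$.
\end{cor}
\begin{proof}
For $t\le T-1$ combine Lemmas \ref{hole} and \ref{reg}. Near a finite endpoint, repeat the last proof with $\chi=1$ on $[T-2,T]$. By \eqref{bc}, the new boundary term satisfies $|\J(T)|\le C|s|(1+\sqrt\rho\,|g|)(T)$.

On $(T-1,T)$, Lemma \ref{hole} gives $\|g\|+\|s\|+\|\dot s\|\le C\rho^{-3/8}$. Since $2\sqrt\rho\,vs=\dot g_2-g_2$, we also have $\|s\|\le C\rho^{-1/2}(1+M)$. Hence
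\[
|g(T)|^2\le C\rho^{-3/8}(1+M),\qquad s(T)^2\le C\rho^{-7/8}(1+M).
\]
So $|\J(T)|\le C\rho^{-1/8}(1+M)$, and again $M\to0$.
\end{proof}

For $T=\infty$ there is therefore a sequence $t\to\infty$ along which $\gamma,\mu,s,\theta,g,\J\to0$ and $K\to1+n=E$. Boundary terms at $+\infty$ are always evaluated along such a sequence.

\begin{prop}\label{budget}
Let $T=\infty$, $q>0$ and $\mu\le1$. Put
\[
D=\int_\R\big(w^2\dot\gamma^2+X^2+2(1-\mu)v\dot s^2\big).
\]
Then
\begin{equation}\label{bud}
\int_\R|g|^2=E,\qquad\int_\R|\dot g|^2=E-2D,\qquad \int_t^\infty|g|^2=E-K(t)-\tfrac12|g(t)|^2 .
\end{equation}
Furthermore,
\begin{equation}\label{wbud}
\int_\R(\ddot w^2+X^2)\le D,\qquad w^2|\gamma|^3\le\tfrac98D .
\end{equation}
\end{prop}
\begin{proof}
Both $K$ and $\J$ vanish at $-\infty$, so \eqref{bud} follows from \eqref{K} and \eqref{J}. For \eqref{wbud}, integrate the identities
\[
w^2\dot\gamma^2=\ddot w^2+\tfrac13w^2\gamma^4-\tfrac23\partial_t(w^2\gamma^3)=w^2(\dot\gamma+\tfrac43\gamma^2)^2-\tfrac89\partial_t(w^2\gamma^3),
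\]
the first over $\R$ and the second over half-lines.
\end{proof}

\section{The lowest Fourier modes}\label{sign}

To use \eqref{cal} we need $q>0$ and $\mu\le1$. Define
\[
\Lambda=q-(\dot p-\gamma p)/m,
\]
which equals $(1-\mu)q$ where $q>0$. Up to a positive factor, $\Lambda$ is the normal component of $\Delta y$. Introduce the operator $\M$, its adjoint and a potential $\Upsilon$ by
\begin{gather*}
\M=m^2-(\partial_t-\gamma)(\partial_t+1),\qquad \M^*=m^2-(\partial_t-1)(\partial_t+\gamma),\\
\Upsilon=(1+\gamma)^2-A-B .
\end{gather*}
Up to a total derivative, $L[0,\phi]$ equals $m^{-2}(\M\phi)^2-\Upsilon\phi^2$. Therefore
\begin{equation}\label{system}
\M q=m^2\Lambda,\qquad\M^*\Lambda=\Upsilon q .
\end{equation}
If $\Lambda\ge0$, the first equation says that $-\ddot U+(1+\gamma)\dot U+m^2U\ge0$. The strong maximum principle then gives $q>0$.

\begin{prop}\label{positive}
Let $m>1$. For $T=\infty$ the minimizer is unique, and it satisfies $q>0$ and $\mu<1$. These inequalities also hold for all minimizers if $T$ is finite and sufficiently large.
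\end{prop}

The proof is by continuity in $m$, in three steps.
\begin{enumerate}
\item If $\Lambda\ge0$, then $\Lambda>0$ (Lemma \ref{contact}). This is the main step.
\item For large $m$ we have $\Lambda\ge0$ (Lemma \ref{large}).
\item The inequality $\Lambda>0$ is stable under perturbation of $m$ and $T$.
\end{enumerate}

We begin with an upper bound. For $m\ge3$, let $W_1(u)$ and $W_2(v)$ be the functions $u+\frac\rho2(u-1)^2$ and $nv+\frac\rho2(v-1)^2$, each minus its minimum over $[0,\infty)$. Up to a constant, $\I^\infty$ equals
\[
\Gamma=\int_\R\big(|\dot P|^2+2\dot q^2+W_1(u)+W_2(v)\big).
\]

\begin{lemma}\label{trial}
We have $\min\Gamma<\sqrt n/1.4$ for $m\ge3$, and $\min\Gamma\le\log m+1.4$ for $m\ge5$.
\end{lemma}
\begin{proof}
Take $k=2$ if $m<5$ and $k=m$ otherwise. With $\rho_1=nk/(k-1)$ and $u_0=\rho/(\rho+2)$, set
\[
w^2=(1-m^{-2})u_0,\qquad v=\begin{cases}k^{-1}(\rho/\rho_1)^{k-1},&\rho\le\rho_1,\\1-n/\rho,&\rho\ge\rho_1.\end{cases}
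\]
Then $v\in C^1$, and $m^2p^2$ equals $k^2v$ and $1/v$ in the two regions. Direct integration gives
\begin{gather*}
\int2\dot q^2=\log k,\qquad\int|\dot P|^2=\frac{(k-1)(3k-1)+E}{4m^2},\qquad\int W_1(u_0)=\frac{1-\log2}2,\\
\int W_2(v)=\frac n4\Big(\frac1{k(k-1)(2k-1)}+\frac1{k-1}+\frac1k-2\log\frac k{k-1}\Big).
\end{gather*}
The function $\eta=u-u_0=(m^2p^2-u_0)/m^2$ is at least $-m^{-2}$. It is nonpositive for $\rho\le2$ and nonnegative for $\rho\ge n$. Since $W_1(u)-W_1(u_0)=\frac{2-\rho}{2+\rho}\eta+\frac\rho2\eta^2$, we obtain
\[
\int\big(W_1(u)-W_1(u_0)\big)\le\frac{\log(n/2)}{2m^2}+\frac1{4m^4}\bigg(\sqrt{\frac{n(k-1)(3k-1)}{2k-1}}+\sqrt2\bigg)^2 .
\]
Here the two square roots are the $L^2(\d\rho)$ norms of $m^2p^2-1$ and $1-u_0$. The first term is at most $0.07$. The second is at most $0.073$ for $k=2$, and at most $0.1$ for $k=m\ge5$. In the latter case also $\int W_2\le0.07$.

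Summing, we get $\Gamma\le1.36+0.071n$ for $7\le n<23$, and $\Gamma\le\log m+1.4$ for $n\ge23$. Both bounds are below $\sqrt n/1.4$.
\end{proof}

Put $\psi=\dot q/m$. For $m\ge2$ we have $\dot p^2+2\dot q^2=(\dot\psi+\psi)^2+2m^2\psi^2\ge-2m\psi\dot\psi$, and hence
\begin{equation}\label{psi}
m\psi(t)^2\le\int_t^\infty(\dot p^2+2\dot q^2).
\end{equation}

\begin{lemma}\label{contact}
If $T=\infty$ and a minimizer satisfies $\Lambda\ge0$, then $\Lambda>0$.
\end{lemma}
\begin{proof}
We know that $q>0$ and $\mu\le1$. Suppose that $\mu(t_0)=1$. Write $j=1+\gamma$ and $\rho_0=\rho(t_0)$. Outside integrals and differential equations, all quantities are evaluated at $t_0$. There $\dot\mu=0$ and $\ddot\mu\le0$, and \eqref{ric} gives $\ddot\mu=\Upsilon$. Thus
\begin{equation}\label{touch}
\theta=2-j,\qquad A+B\ge j^2,\qquad K=2j(a-b)-uj^2 .
\end{equation}
Set $Z=E\rho_0$, $G=A^2+B^2$ and
\[
Z_-=\frac{\rho_0}2\int_{-\infty}^{t_0}\rho|\dot\sigma|^2,\qquad Z_+=\frac{\rho_0}2\int_{t_0}^\infty\frac{\dot A^2+\dot B^2}\rho .
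\]
The integrands are $|\dot g-g|^2$ and $|\dot g+g|^2$. So \eqref{bud} implies
\begin{equation}\label{Z}
G+Z_-+Z_+\le Z .
\end{equation}

\emph{Step 1: the region $t<t_0$.} We claim that
\begin{equation}\label{left}
\sqrt{Z_-}\ge4-\max(B,0),\qquad\text{and}\qquad Z_-+A^2\ge12\ \text{ if }j<0 .
\end{equation}
The function $\omega=4-j^2+A$ vanishes at $-\infty$ and solves
\[
\dot\omega=\rho\dot a-\tfrac12\omega(4-\omega)-\tfrac12(2j-4+\omega)^2 .
\]
Hence $\min(\omega(t_0),4)\le\int_{-\infty}^{t_0}\rho|\dot a|\le\sqrt{Z_-}$. As $\omega(t_0)\ge4-B$, the first claim follows.

Next let $c^2=Z_-+A(t_0)^2$. For $t\le t_0$,
\[
A(t)^2\le\frac{\rho(t)}2\int_{-\infty}^{t_0}\frac{\dot A^2}\rho\le c^2e^{2(t-t_0)} .
\]
The equation $\ddot f=(1-ce^{t-t_0})f$ is solved by the Bessel function $J_2(x)$, where $x=2\sqrt c\,e^{(t-t_0)/2}$. For this solution $1+\dot f/f=xJ_1(x)/(2J_2(x))$, which is positive for $0<x<3.83$. If $c^2<12$, then $x<3.73$ up to $t_0$, and Sturm comparison gives $j>0$. This proves \eqref{left}.

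\emph{Step 2: the region $t>t_0$.} Let $\chi=\rho_0/\rho$. A second solution of \eqref{ric} on $[t_0,\infty)$ is
\begin{gather*}
(\gamma^*,s^*,\mu^*,\theta^*)=(-\chi,\,0,\,\chi,\,3\chi+\chi^2),\\
A_1^*=2\chi+\chi^2,\qquad B_1^*=(n-4)\chi^2-6\chi .
\end{gather*}
Let $L^*$ be the corresponding density. Apply \eqref{cal} to each term of
\[
L[w,q]-L[\e/m,1]-L^*[w,q]+L^*[\e/m,1].
\]
The squares vanish in the first term and are nonnegative in the next two. In the last term they add up to $E\chi^2$. Integration gives
\[
\int_{t_0}^\infty\big(|g|^2+(1-A_1^*)a+(n-B_1^*)b\big)\le\frac E4-j(a-b)+2b .
\]
Define
\[
f_1=1-\chi-\tfrac13\chi^2,\qquad f_2=E(1-\tfrac13\chi^2)-1+3\chi+\tfrac53\chi^2 .
\]
Then $\partial_\chi(\chi f_1)=1-A_1^*$ and $\partial_\chi(\chi f_2)=n-B_1^*$. After an integration by parts, the linear terms on the left equal
\[
-\frac a6+\Big(\frac E3+\frac{11}6\Big)b+\int_{t_0}^\infty\frac{f_1\dot A+f_2\dot B}{2\rho}.
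\]
We apply the Cauchy--Schwarz inequality to the integral, with
\[
N:=\int_0^1(f_1^2+f_2^2)\,\d\chi=\frac{146}{45}+\frac{29}{18}E+\frac45E^2 .
\]
We evaluate $\int_{t_0}^\infty|g|^2$ by \eqref{bud} and \eqref{touch}, and multiply by $\rho_0$. The result is
\[
\tfrac34Z-\tfrac12G\le S+\tfrac12\sqrt{NZ_+},
\]
where
\[
S=\frac{A+B}6-\frac{EB}3+H,\qquad H=j(A-B)-\rho uj^2\le\frac{(A-B)^2}{4\rho u}.
\]
Using \eqref{Z} and maximizing over $Z_+$, we obtain
\begin{align}
\tfrac14G+\tfrac34Z_-&\le S+N/12,\label{one}\\
\tfrac14Z+\tfrac12Z_-&\le S+N/8.\label{two}
\end{align}
If $B<0$, then $Z_-\ge16$ and $A\ge|B|$. Also $0\le A-B\le\rho u$, so $H\le(A-B)/4$. Therefore
\begin{equation}\label{Bneg}
S\le\Big(\frac{\max(E,8)}3+\frac12\Big)\sqrt{G/2}\qquad\text{if }B<0 .
\end{equation}
If $A<0$, then $|A|\le B$, so $a^2\le E^2/(2Z)$. Consequently, for either sign of $A$,
\begin{equation}\label{Hsmall}
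Z\ge2E^2\quad\text{implies}\quad u\ge\tfrac12\ \text{ and }\ H\le E .
\end{equation}

\emph{Step 3: $E\le8$.} Here $N/12<5.62$. We contradict \eqref{one} in three cases.

(a) Let $B<0$. By \eqref{Bneg}, $S-G/4\le\frac12(19/6)^2<5.02$, whereas $\frac34Z_-\ge12$.

(b) Let $B\ge0$ and $H\le2$. Using \eqref{left} and minimizing over $A$ and $B$, we find
\[
\tfrac14G+\tfrac34Z_--S\ge10-\tfrac1{36}-\big(\tfrac{37}{12}-\tfrac E6\big)^2 .
\]
The right side is concave in $E$, and it exceeds the convex function $N/12$ at $E=0$ and $E=8$.

(c) Let $B\ge0$ and $H>2$. If $A\ge0$, we would have $H\le G/(4\rho)\le2$. So $A<0$, and then $j<0$. Since $Z\ge B^2+Z_-\ge8$, \eqref{Hsmall} forces $E>2$. By \eqref{Z} and \eqref{left}, $Z\ge12+A^2$, and so
\[
\rho u=Z/E+A\ge12/E-E/4\ge2-E/3 .
\]
It follows that $H\le\frac18(A-B)^2+\frac E3j^2\le\frac18(A-B)^2+\frac E3(A+B)$. Using \eqref{left} again,
\[
\tfrac14G+\tfrac34Z_--S\ge\tfrac34Z_-+\tfrac E3|A|-\tfrac1{18}\ge E-\tfrac1{18}>N/12 .
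\]

\emph{Step 4: $E\ge8$ and $\rho_0\ge2E$.} Now $Z\ge2E^2$, and we contradict \eqref{two}. If $B<0$, then \eqref{Bneg} gives $\frac14Z+\frac12Z_--S\ge E^2/6-E/2+8$. If $B\ge0$, then \eqref{Hsmall} gives $\frac14Z-S\ge E^2/2-4E/3$. Both quantities exceed $N/8$.

\emph{Step 5: $E\ge8$ and $n/2\le\rho_0\le2E$.} Integrate \eqref{cal} for $(w,q)$ over $\R$ and for $(\e/m,1)$ over $(t_0,\infty)$, and subtract. Since $\gamma+\theta=1$ at $t_0$ and $\int|g|^2=E$, this yields
\[
E+\int_{-\infty}^{t_0}(A+B+u+nv)+\int_{t_0}^\infty(a+nb)\le1 .
\]
Let $c\in\{0,n\}$. In the first integral use $u+nv\ge(u+cv)\rho/\rho_0$. Then integrate by parts in both integrals and apply Cauchy--Schwarz:
\begin{multline*}
(2n+1+c)\rho+(\rho+2)(A+B)+(n+c-2)B\\
\le\sqrt{((\rho+1)^2+(\rho+c)^2)Z_-}+\sqrt{(1+n^2)Z_+}.
\end{multline*}
We have $A+B\ge0$ and $B\ge-\sqrt{G/2}$. So \eqref{Z} implies
\[
(2n+1+c)^2\rho-(n+1)\Big[(\rho+1)^2+(\rho+c)^2+1+n^2+\tfrac12(n+c-2)^2\Big]\le0 .
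\]
The left side is concave in $\rho$. For $c=0$, its values at $\rho=n/2$ and $\rho=n$ are $n^2-\frac52n-4$ and $\frac12(n^3+n^2)-3n-4$. For $c=n$, its values at $\rho=n$ and $\rho=2E$ are $n^3-n-4$ and $(n+1)(2n^2-8n-14)$. All four are positive for $n\ge7$, a contradiction.

\emph{Step 6: $E\ge8$ and $\rho_0\le n/2$.} For $t<t_0$ we have $W_2\ge nv/2$, and hence $2\dot q^2+W_2\ge\sqrt n\,\dot v$. With \eqref{psi}, this gives $\Gamma\ge\sqrt n(q^2+\psi^2)$. On the other hand $u+v\ge2$, $w\le1$ and $m\ge3$, so
\[
1\le p^2+q^2=(\psi+q/m)^2+q^2\le1.4(\psi^2+q^2).
\]
This contradicts Lemma \ref{trial}.
\end{proof}

\begin{lemma}\label{large}
For $T=\infty$ and sufficiently large $m$, every minimizer satisfies $\Lambda\ge0$.
\end{lemma}
\begin{proof}
In this proof constants are independent of $m$, and $o(1)$ refers to $m\to\infty$, uniformly in $t$.

Let $\bar q=(1-n/\rho)_+^{1/2}$. We have $\Gamma=O(\log m)$ and $W_2\ge\frac n2\min(1,(v-\bar q^2)^2)$. Together with the bound on $\int\dot q^2$, this gives $|q|=\bar q+o(1)$. By continuity and \eqref{normal}, $q=\bar q+o(1)$. Likewise $u=1+o(1)$ for $\rho\ge m^2$, and \eqref{psi} gives $p=o(1)$ everywhere.

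Lemma \ref{reg} therefore applies with $\rho(t_1)=2m^2$ and $\delta=o(1)$. Let $\rho(t_2)=15m^2$. For $t\ge t_2$ we get $\Lambda>0$, $\gamma=o(m)$ and $|\Upsilon|\le C\rho$. At a critical point of $\gamma$ we have $\gamma^2=A_1\le1+\rho p^2$ by \eqref{wle1}. So $\gamma=o(m)$ on all of $\R$. Finally, \eqref{wle1} gives $a+b\le-1/40$ for $\rho\le30m^2$, and thus $\Upsilon\ge\rho/40$ there.

We compare with the profile obtained by replacing $\Lambda$ by $|\Lambda|$. Let $\Lambda_\pm$ be the positive and negative parts of $\Lambda$, and suppose that $\Lambda_-\not\equiv0$. Let $q^\pm$ be the bounded solutions of $\M q^\pm=m^2\Lambda_\pm$, and $p^\pm=(\dot q^\pm+q^\pm)/m$. By the maximum principle, $q^\pm>0$, $q=q^+-q^-$, and $q^\pm=O(e^t)$ at $-\infty$ for fixed $m$. Also
\[
q^-(t)\le q^-(t_2)e^{-m(t-t_2)/2}\qquad(t\ge t_2).
\]
The quotients $z=mp^\pm/q^\pm$ satisfy $\dot z\le m^2+(1+\gamma)z-z^2$. They do not blow up in either time direction, so $|z|\le2m$. Thus $|p^\pm|\le2q^\pm$.

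We have $\Lambda_-\le o(1)+|\dot p|/m$. For fixed $\eta>0$, test the equation for $q^-$ with $f=(q^--\eta)_+$. For large $m$ this gives $\int(\dot f^2+m^2f^2)\le C\int\dot p^2$, and so $\sup f^2\le C(\log m)/m$. Hence $q^-=o(1)$ and $q^+\le2$.

The competitor $(w,q^++q^-)$ changes the strain by $4(p^+p^-,q^+q^-)$. By \eqref{diff} and $\Lambda_+\Lambda_-=0$, it changes the energy by at most
\[
4\int_\R q^+q^-\big(-\Upsilon+34\rho\,q^+q^-\big).
\]
The integrand is negative for $\rho\le30m^2$. Since $|\dot q^-|\le3mq^-$, the interval $[t_2,t_2+1/m]$ contributes at most $-cm\,q^-(t_2)$. The region $\rho\ge30m^2$ contributes at most $Cm^2e^{-cm}q^-(t_2)$. For large $m$ this contradicts minimality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
Let $\mathcal S$ be the set of $m>1$ for which some minimizer with $T=\infty$ has $\Lambda\ge0$. It is nonempty by Lemma \ref{large} and closed in $(1,\infty)$ by Lemma \ref{compact}.

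Let $m\in\mathcal S$. Lemma \ref{contact} gives $\mu<1$. By \eqref{diff} and \eqref{cal}, any other minimizer satisfies $\dot{\tilde w}=\gamma\tilde w$ and $\dot{\tilde q}=s\tilde q$. By \eqref{normal} it coincides with $(w,q)$.

Now let $(m_i,T_i)\to(m,\infty)$. By Lemma \ref{compact}, the corresponding minimizers converge to $(w,q)$. With Corollary \ref{tail}, this shows that for each fixed $t_-$ we have $q_i,\Lambda_i>0$ on $[t_-,T_i]$ for large $i$.

On $(-\infty,t_-]$ the stress is $O(\rho)$, uniformly in $i$. So $\gamma_i-1$, $\dot\gamma_i$ and $\Upsilon_i-4$ are as small as we wish there if $t_-$ is sufficiently negative. Evaluate \eqref{system} at negative minima of $q_i$ and $\Lambda_i$. For an arbitrarily small $\eta>0$, we obtain
\[
\sup(q_i)_-\le\frac{m_i^2}{m_i^2+1-\eta}\sup(\Lambda_i)_-\le\frac{m_i^2(4+\eta)}{(m_i^2+1-\eta)^2}\sup(q_i)_- .
\]
Since $4m^2<(m^2+1)^2$, both negative parts vanish. The strong maximum principle gives $q_i,\Lambda_i>0$.

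Taking $T_i=\infty$ shows that $\mathcal S$ is open, so $\mathcal S=(1,\infty)$. Taking $m_i=m$ proves the assertion for finite $T$.
\end{proof}

\section{The higher Fourier modes}\label{higher}

Consider a minimizer as in Proposition \ref{positive}, and put
\[
\nu=-\dot\mu-\mu(\gamma+s)=\frac{p\ddot w/w-\ddot p}{mq},\qquad\Theta=\nu+2s=\theta-\mu(1-s).
\]
By \eqref{ric} and \eqref{prim},
\begin{equation}\label{Theta}
B_1=\dot\Theta+2s^2-\nu(1-s).
\end{equation}
Let $\zeta$ be the solution of
\begin{equation}\label{zeta}
\dot\zeta=B_1+4m^2-\tfrac12\zeta^2,\qquad\zeta(-\infty)=\alpha:=\sqrt{10m^2-4}.
\end{equation}
It exists near $-\infty$, and it can only cease to exist by tending to $-\infty$. Where it exists, every $\phi$ satisfies
\begin{equation}\label{calhigh}
2\dot\phi^2+(B_1+4m^2)\phi^2\ge\partial_t(\zeta\phi^2).
\end{equation}

\begin{prop}\label{global}
If $T$ is infinite or sufficiently large, then $\zeta$ exists up to $T$, and $\zeta-\Theta\ge m$ near $T$.
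\end{prop}

We first take $T=\infty$. Near the tip we use a pointwise bound on $B$, and further out an integral bound on $\nu$ and $s$. Let $d=D/E\in(0,\frac12)$. By \eqref{bud}, $|g|^2\le E\sqrt{1-2d}$. Define $t_1$ by
\[
E\sqrt{1-2d}\,\rho(t_1)=(4m^2-1)^2 .
\]
Then for all $t$,
\begin{equation}\label{point}
B_1+4m^2\ge5m^2-2-(4m^2-1)e^{t-t_1}.
\end{equation}

\begin{lemma}\label{outer}
Let $F=|\nu|+3.1|s|$ and $\lambda=2\sqrt2\,m-1$. Then $\int_{t_1}^\infty F^2<\frac43\lambda$.
\end{lemma}
\begin{proof}
All norms and suprema refer to $[t_1,\infty)$. Introduce the numbers
\begin{gather*}
x=\frac E{3m^2}<\frac13,\qquad\ell=1+x,\qquad\omega^2=\frac{(1-d)\sqrt{1-2d}}2\le\frac{(1-d)^2}2,\\
\bar d=\max(d,0.3),\qquad\kappa=\sqrt{d/\bar d}\le1 .
\end{gather*}
Note that $m^{-2}=1-3x$ and $4m^2-1=3m^2\ell$.

\emph{Step 1: the strain.} We have $|\sigma|\le1-1/\ell$. Hence $1/\ell\le u,v\le\ell$ and $u/v\le\ell^{\sqrt2}\le\ell^{3/2}$. Write $f=\sqrt u$. By \eqref{bud}, $\int_\R\frac\rho2|\dot\sigma|^2=E-D$, and therefore
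\[
\int_{t_1}^\infty\rho(\dot f^2+\dot q^2)\le\rho(t_1)x^2\omega^2/\ell .
\]
Integrate the identity
\[
\rho(\dot f+f-q)^2+\rho(\dot q+q-f)^2=\rho(\dot f^2+\dot q^2)+\partial_t\big(\rho(f-q)^2\big),
\]
and the same identity with $f$ replaced by $1$. The boundary term at infinity vanishes, because $g\to0$. We obtain
\begin{equation}\label{L2}
\|s\|\le x\omega,\qquad\Big\|\frac{mp}{\sqrt u}-1\Big\|\le x\omega,\qquad\delta:=\Big\|p-\frac1m\Big\|\le\frac{x\omega}{m\sqrt\ell}.
\end{equation}

\emph{Step 2: we claim that $m^2w^2\ge E\bar d$.} Let $z=\ell m^2w^2/E$, which tends to $\ell$ at infinity. Since $1-z\le(m^2p^2/u-1)/E$, \eqref{L2} and \eqref{wbud} give
\[
\|(1-z)_+\|\le\frac{(1+m)\omega}{3m^2},\qquad|\dot z|\le(9\ell m^2d)^{1/3}z^{2/3}.
\]
If the claim fails, then $z$ crosses the interval $[\ell\bar d,1]$. In that case
\[
\int_{\ell\bar d}^1(1-z)^2z^{-2/3}\,\d z\le(9\ell m^2d)^{1/3}\frac{(1+m)^2\omega^2}{9m^4}.
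\]
By Jensen's inequality the left side is at least $\frac13(1-\ell\bar d)^3\big(\frac{1+3\ell\bar d}4\big)^{-2/3}$. We use $1-\ell\bar d\ge(1-x)(1-\bar d)$ and $1+3\ell\bar d\le\ell(1+3\bar d)$. This yields $1\le0.5504\,\Pi_1\Pi_2$, where
\[
\Pi_1=\frac{\ell m^{-4/3}(1+1/m)^2}{4(1-x)^3},\qquad\Pi_2=\frac{d^{1/3}(1+3\bar d)^{2/3}(1-d)\sqrt{1-2d}}{(1-\bar d)^3}.
\]
Now $\Pi_1\le(1+x)(1-2x)(1-\frac34x)^2(1-x)^{-3}$. In the power series of the logarithm of this bound, only the linear coefficient is positive. So $\log\Pi_1\le\frac x2-\frac{25}{16}x^2\le0.04$.

For $d\le0.3$ we have $\Pi_2\le4.473\,d^{1/3}(1-d)^2<1.72$. For $d\ge0.3$ put $\tau=d/(1-d)$. The inequality of arithmetic and geometric means gives
\[
\Pi_2=\tau^{1/3}(1+4\tau)^{2/3}\sqrt{1-\tau^2}\le\frac{(2+14\tau)\sqrt{1-\tau^2}}{3\cdot6^{1/3}}\le\frac3{6^{1/3}}<1.72 .
\]
Since $0.5504\cdot e^{0.04}\cdot1.72<0.99$, the claim follows. By \eqref{wbud}, it implies
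\[
|\gamma|\le\bar\gamma:=(9m^2\kappa^2/8)^{1/3}.
\]

\emph{Step 3: the estimate for $\nu$.} We have $\ddot p=X+\gamma\dot p+s\dot p-\gamma sp$. In particular $Y=\|\ddot p\|$ is finite. The Hardy--Littlewood inequality $\|\dot f\|^2\le2\|f\|\|\ddot f\|$ on a half-line \cite[Theorem 259]{HLP} gives $\|\dot p\|^2\le2\delta Y$. Hence $\sup\dot p^4\le8\delta Y^3$. By Young's inequality,
\[
Y\le\|X\|+\Big(\frac Y4+2\bar\gamma^2\delta\Big)+\Big(\frac Y{12}+1458\|s\|^4\delta\Big)+\bar\gamma\sqrt\ell\,\|s\| .
\]
We solve for $Y$ and insert the result in the formula for $\nu$. The terms with $\ddot w$ and $X$ are combined by Cauchy--Schwarz and \eqref{wbud}. Step 2 gives $p^2/(m^2vw^2)\le\ell^{3/2}/(E\bar d)-1/(m^2\ell)$, so together they contribute at most
\[
\kappa\Big(\ell^{3/2}+3x\bar d\big(\tfrac94\ell-\ell^{-1}\big)\Big)^{1/2}\le\kappa\big(1+x(0.75+2.5\bar d)\big).
\]
To check this, square both sides and use $\ell^{3/2}\le1+\frac32x+\frac38x^2$, $\ell^{-1}\ge1-x$ and $3x^2\le x$. By \eqref{L2}, the other terms contribute at most
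\[
x\Big(\big(3.25m^{-2/3}+1.57\ell\big)\kappa^{2/3}\omega+2187x^4(1-3x)\omega^5\Big)\le x\big(4.82\kappa^{2/3}\omega+2.22\omega^5\big).
\]
From $\omega\le(1-d)/\sqrt2$, treating $d\le0.3$ and $d\ge0.3$ separately, we get
\[
\kappa^{2/3}\omega\le\tfrac57(1-\bar d),\qquad\omega\le\tfrac12+\tfrac12(1-\kappa).
\]
The second bound and $\omega^2\le\frac12$ imply $3.1\omega+2.22\omega^5\le1.62+3(1-\kappa)$. Altogether,
\[
\|F\|\le\kappa+3x(1-\kappa)+x\big(0.75+2.5\bar d+3.45(1-\bar d)+1.62\big)\le1+5.6x .
\]
With $\Xi=1+5.6x$, the inequality $\Xi^2<\frac43\lambda$ is equivalent to
\[
(8.6-3\Xi)(4+3\Xi^2)^2<716.8 .
\]
For $\Xi\ge1$ the left side is maximal at $\Xi=2.170\ldots$, where it is less than $690$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{global}]
Put $\xi=\zeta-\Theta+1$ and $f=\nu+s$. By \eqref{Theta} and \eqref{zeta},
\begin{equation}\label{xi}
\dot\xi=4m^2+\xi-\tfrac12-\tfrac12(\xi+f)^2+s(2-\xi)+\tfrac12s^2 .
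\end{equation}
Let first $T=\infty$. Write $\tau=t-t_1$ and $N(t)=\int_{t_1}^tF^2$.

\emph{Step 1: a lower barrier.} We have $\alpha-\sqrt2m\ge1$. By \eqref{point}, the function $\alpha-(\alpha-\sqrt2m)e^\tau$ is therefore a subsolution of \eqref{zeta} for $\tau\le0$. So $\zeta(t_1)\ge\sqrt2m$.

Let $c_1=1+\sqrt2m$ and $\tau_0=\min(\frac12,\frac2m)$. Distinguishing $m\le4$ and $m\ge4$, one checks
\[
1+0.6(4m^2-1)\tau_0\le\tfrac12c_1^2,\qquad\tfrac43\lambda\le c_1^2\tau_0\le4\sqrt2m .
\]
For $0\le\tau\le\tau_0$ we have $e^\tau-1-\tau\le0.6\tau^2$, and thus
\[
\underline\zeta:=\sqrt2m-\tau-(4m^2-1)(e^\tau-1-\tau)\ge\sqrt2m-\tfrac12c_1^2\tau\ge-\sqrt2m .
\]
In particular $\frac12\underline\zeta^2\le m^2$, and \eqref{point} shows that $\underline\zeta$ is a subsolution. So $\zeta$ exists on this interval, and $\zeta+1\ge c_1-\frac12c_1^2\tau$ there.

\emph{Step 2: there is $t_2\in[t_1,t_1+\tau_0]$ with $\xi(t_2)\ge-N(t_2)/2$.} Otherwise
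\[
F\ge\Theta=\zeta+1-\xi>c_1+\tfrac12(N-c_1^2\tau)
\]
on the whole interval. By continuity this forces $F>c_1$ there. Then $N(t_1+\tau_0)\ge\frac43\lambda$, contrary to Lemma \ref{outer}.

\emph{Step 3: no blow-up after $t_2$.} Let $\Omega(\xi)=2\xi-\frac23\xi^3/\lambda^2$. On $[-\lambda,0]$ this function increases from $-\frac43\lambda$ to $0$, and $\Omega(\xi)\ge2\xi$. For $\xi$ in this range, \eqref{xi} gives $\dot\xi\ge\frac12(\lambda^2-(\xi+f)^2)+s(2-\xi)$. With $Q=\lambda^2-\xi^2-\xi f$, it follows that
\begin{align*}
\partial_t\Omega(\xi)&\ge-f^2+\lambda^{-2}\big(Q^2+2s(2-\xi)(Q+\xi f)\big)\\
&\ge-\big(|f|+(1+2/\lambda)|s|\big)^2\ge-F^2 .
\end{align*}
Hence $\Omega(\min(\xi,0))\ge-N(t)$ for $t\ge t_2$. By Lemma \ref{outer}, $\zeta$ exists globally and $\inf_{t\ge t_2}\xi>-\lambda$.

\emph{Step 4: conclusion.} For bounded $\xi$, equation \eqref{xi} reads
\[
\dot\xi=4m^2-\tfrac12(\xi-1)^2+O(F+F^2).
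\]
The unperturbed right side is positive between $-\lambda$ and $1+2\sqrt2m$. By Corollary \ref{tail}, the integral of the error over unit intervals tends to $0$ as $t\to\infty$, uniformly in $T$. So for $T=\infty$ we have $\xi>1+2m$ for all large $t$.

For finite $T$, fix a large $t_3$. As $T\to\infty$, the minimizers converge to the one for $T=\infty$, and $B$ converges in $L^1(-\infty,t_3)$. By continuous dependence in \eqref{zeta}, $\zeta$ exists up to $t_3$ and $\xi(t_3)>1+2m$ for large $T$. The uniform smallness of the error then keeps $\xi\ge1+m$ on $[t_3,T]$.
\end{proof}

\section{Symmetry and uniqueness}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
The functional $\hat I_h$ is well defined by Lemma \ref{coercive}. Let $T$ be infinite or sufficiently large, and let $y$ be given by a radial minimizer. Proposition \ref{positive} and $w>0$ give the signs in \eqref{radial}.

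Let $\tilde y$ be any deformation of finite energy, with Fourier data $(f,\phi)$. As in \eqref{diff}, for finite $t\le T$,
\begin{equation}\label{last}
\I^t(\tilde y)-\I^t(y)=\int_{-\infty}^t\Big(\frac\rho2\langle|\tilde\Sigma-\Sigma|^2\rangle+\sum L_k-L[w,q]\Big)-(\tilde v-v)(t),
\end{equation}
where $L_k=\dot f^2+A_1f^2+2\dot\phi^2+(B_1+k^2-m^2)\phi^2$. We have $L_0=L[f,0]$, and for $k\ge m$,
\[
L_k=\frac{m^2}{k^2}L[0,\phi]+\Big(1-\frac{m^2}{k^2}\Big)\big(2\dot\phi^2+(B_1+k^2)\phi^2\big).
\]
The second term is present only for $k\ge2m$. By \eqref{cal}, \eqref{calhigh} and Propositions \ref{positive} and \ref{global}, each $\int_{-\infty}^tL_k$ is the integral of a nonnegative function plus a boundary term at $t$. This term is $\gamma f^2$ for $k=0$. For $k\ge m$ it is
\[
\gamma f^2+\frac{m^2}{k^2}\big(2\mu\phi\dot\phi+\theta\phi^2\big)+\Big(1-\frac{m^2}{k^2}\Big)\zeta\phi^2 .
\]
There is no contribution from $-\infty$, where the coefficients are bounded and $f,\phi,\dot\phi\to0$.

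If $t=T<\infty$, then \eqref{bc} gives $\Theta(T)=1$. All boundary terms in \eqref{last} then add up to
\begin{equation}\label{rest}
\sum_{k\ge2m}\Big(1-\frac{m^2}{k^2}\Big)(\zeta-\Theta)\phi^2\ge0 .
\end{equation}
If $T=\infty$, let $t\to\infty$ along a sequence on which $\gamma,\mu,\theta,\Theta\to0$. We have $|\dot\phi|\le k|f|+|\phi|$ and $\tilde u,\tilde v\to1$. So the boundary terms equal \eqref{rest} up to $o(1)$. In both cases $\I^T(\tilde y)\ge\I^T(y)$.

Suppose that equality holds. Then $\tilde\Sigma=\Sigma$, and the squares in \eqref{cal} vanish for every mode. So $f$ is a multiple of $w$ for $k=0$. Since $\mu<1$, each $\phi$ is a multiple of $q$. For $k\ge2m$ the multiple is zero, because \eqref{rest} must vanish, or tend to zero if $T=\infty$. Hence
\[
\tilde y=e_0+U\cos(m\varphi)\,e_1+U\sin(m\varphi)\,e_2+Ve_3
\]
with constant vectors $e_i$. From $|\tilde y_2|^2=v$ we see that $e_1,e_2$ are orthonormal. Then $\tilde y_1\cdot\tilde y_2=0$ gives $e_3\perp e_1,e_2$, and $|\tilde y_1|^2=u$ gives $|e_3|=1$. This proves (i) and (iii).

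For (ii) we use Lemma \ref{hole} with $T=\infty$. On $(t,\infty)$ it gives $\|\sigma-\bar\sigma\|=O(\rho^{-3/2})$ and $\|\dot\sigma\|+\|\ddot b\|=O(\rho^{-1})$. By interpolation,
\[
\sigma=\bar\sigma+O(\rho^{-5/4}),\qquad\dot b=2n/\rho+O(\rho^{-9/8}).
\]
Therefore $q=1-n/(2\rho)+O(\rho^{-5/4})$ and
\[
w^2=u-\frac{(v+\dot v/2)^2}{m^2v}=\frac{\e^2}{m^2}\Big(1-\frac2\rho\Big)+O(\rho^{-9/8}).
\]
Inserting $\rho=2r^2/h^2$ completes the proof.
\end{proof}

\end{document}
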